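\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\let\eps\varepsilon
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}

\title{Exact Ramsey numbers of odd cycles of polynomial length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jenssen and Skokan proved that the Bondy--Erd\H{o}s formula
\[
R_k(C_n)=2^{k-1}(n-1)+1
\]
holds for every odd $n$ beyond an ineffective threshold depending on $k$. We show that the true threshold is $k^{\Theta(1)}$: the formula holds for all odd $n\geq Ak^9$, where $A$ is an absolute constant, and fails for all odd $3\leq n\leq\frac34k^{1/13}$. Both statements rest on new bounds for a problem of Erd\H{o}s and Graham, who asked for the least $L(k)$ such that every $k$-colouring of $K_{2^k+1}$ has a monochromatic odd cycle of length at most $L(k)$. We prove that $\frac34k^{1/13}<L(k)\leq1000k^2$. The previous bounds were $2^{\Omega(\sqrt{\log k})}$ and $O(k^{3/2}2^{k/2})$.
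\end{abstract}

\maketitle

\section{Introduction}

A basic task in Ramsey theory is to find, for a graph $G$ and an integer $k$, the \emph{$k$-colour Ramsey number} $R_k(G)$. This is the smallest $N$ for which a monochromatic copy of $G$ appears however the edges of $K_N$ are coloured with $k$ colours. Few exact values are known once $k\geq3$, and odd cycles have long served as a test case. For two colours we have $R_2(C_n)=2n-1$ for odd $n\geq5$, by work of Bondy and Erd\H{o}s~\cite{BE}, Faudree and Schelp~\cite{FS} and Rosta~\cite{Ros}. For more colours one may start from a monochromatic $K_{n-1}$ and repeatedly join two copies of the current colouring by a new colour. This construction of Erd\H{o}s and Graham~\cite{EG} gives
\begin{equation}\label{eq:EG}
R_k(C_n)\geq2^{k-1}(n-1)+1
\end{equation}
for odd $n$. A conjecture attributed to Bondy and Erd\H{o}s~\cite{BE} says that it cannot be improved.

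\begin{conjecture}\label{conj}
Equality holds in \eqref{eq:EG} for all $k\geq2$ and all odd $n\geq5$.
\end{conjecture}

For $k=3$ the conjecture was proved asymptotically by \L uczak~\cite{Luc}, and exactly for large $n$ by Kohayakawa, Simonovits and Skokan~\cite{KSS}. For general $k$, \L uczak, Simonovits and Skokan~\cite{LSS} came within a factor $O(k)$ for large $n$. Jenssen and Skokan~\cite{JS} then proved the conjecture for every fixed $k$ and all sufficiently large $n$. Their argument uses the regularity lemma and compactness, and gives no bound on how large $n$ has to be. As far as we know, no such bound has appeared since. Some restriction on $n$ is needed, because Day and Johnson~\cite{DJ} disproved the conjecture for fixed $n$ and large $k$. (For recent bounds in that regime see~\cite{ACJMR,Ste}.) Our main result is that a polynomial restriction is enough.

\begin{theorem}\label{main}
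There is an absolute constant $A$ such that for every $k\geq2$ and every odd $n\geq Ak^9$,
\[
R_k(C_n)=2^{k-1}(n-1)+1.
\]
\end{theorem}

This is best possible apart from the value of the exponent.

\begin{theorem}\label{fail}
If $n$ is odd and $3\leq n\leq\frac34k^{1/13}$, then $R_k(C_n)>(2^{k-1}+1)(n-1)$.
\end{theorem}

The range of Conjecture~\ref{conj} is tied to another question from~\cite{EG}. Every $k$-colouring of $K_{2^k+1}$ has a monochromatic odd cycle. Let $L(k)$ be the least integer such that there is always one of length at most $L(k)$. Erd\H{o}s and Graham asked how $L(k)$ grows. Day and Johnson~\cite{DJ} showed that $L(k)\geq2^{\Omega(\sqrt{\log k})}$, and Zhu~\cite{Zhu} gave a related construction for Shannon capacities. The first non-trivial upper bound, $2^k/k^{1-o(1)}$, is due to Gir\~ao and Hunter~\cite{GH}, and Janzer and Yip~\cite{JY} improved it to $O(k^{3/2}2^{k/2})$. The bounds of~\cite{DJ} and~\cite{JY} are the best previous ones that we know of; see also~\cite{LX}. Equality in \eqref{eq:EG} forces $n\geq L(k-1)$, so Theorem~\ref{main} requires an exponential improvement on~\cite{JY}. We show that $L(k)=k^{\Theta(1)}$.

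\begin{theorem}\label{girth}
For every $k\geq1$ we have $\frac34k^{1/13}+1<L(k)\leq1000k^2$.
\end{theorem}

The upper bound in Theorem~\ref{girth} is a dimension argument, and the lower bound is an explicit recursive construction. Theorem~\ref{main} is deduced from the upper bound by showing that a counterexample could be condensed to a $k$-colouring on more than $2^k$ vertices with no short monochromatic odd cycle. We use neither the regularity lemma nor the theorem of Jenssen and Skokan, although their view of the extremal colourings as perfect matchings of the hypercube guides the proof. Section~\ref{sec:overview} gives a fuller outline.

\section{Notation and Terminology}

We write $[k]=\{1,\ldots,k\}$, and $\log$ is the natural logarithm. Colourings are colourings of edges with colours from $[k]$, and $G_j$ is the graph formed by the edges of colour $j$ in a coloured graph $G$. The numbers of vertices and edges of a graph $H$ are $v(H)$ and $e(H)$, and $d_H$ is the distance in $H$. The length $|P|$ of a walk $P$ is its number of edges. We often use the fact that a closed walk of odd length contains an odd cycle. Implied constants are absolute.

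We quote two results. The first is Dirac's theorem~\cite{Dir} that a graph on $n\geq3$ vertices with minimum degree at least $n/2$ is Hamiltonian. The second is the case $\beta=0.4$ of a stability theorem of Nikiforov and Schelp~\cite{NS}.

\begin{theorem}[\cite{NS}]\label{NS}
Let $n\geq5$ and let $K_{\lfloor1.6n\rfloor}$ be $2$-coloured with no monochromatic $C_n$. Then all but one of the vertices can be split into two sets, each of size at least $0.6n-2$, so that the edges inside the sets have one colour and the edges between them have the other.
\end{theorem}

\section{Blow-ups and the Hypercube}\label{sec:overview}

\subsection{Blow-ups}
We first explain why $L(k)$ is relevant.

\begin{proof}[Proof of Theorem~\ref{fail}, assuming Theorem~\ref{girth}]
We have $n\leq\frac34(k-1)^{1/13}+1<L(k-1)$. So there is a $(k-1)$-colouring of $K_{2^{k-1}+1}$ with no monochromatic closed walk of length $n$. As in~\cite{DJ}, replace each vertex by a clique of size $n-1$ in colour $k$. The resulting colouring has no monochromatic $C_n$.
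\end{proof}

\subsection{The Proofs: An Overview}
If all colour classes of $K_N$ are bipartite, then recording the side of a vertex in each colour gives an injection into $\{0,1\}^k$, so $N\leq2^k$. In Section~\ref{sec:upper} we replace sides by half-dimensional subspaces, which can vary slowly along a graph with no short odd cycles. The Lov\'asz theta function used in~\cite{JY} bounds $N$ up to a factor $1+o(1)$. Counting dimensions loses nothing as long as a certain projection is injective, and for this it suffices that the error in each colour is $O(1/k)$.

In Section~\ref{sec:lower} we colour the pairs in $\{0,1\}^k$ so that one more vertex can be added. The colouring is built from a gadget with an error parameter. Three copies of the gadget combine to reduce the error by a factor $8/9$, and a gadget with no error gives the colouring.

For Theorem~\ref{main}, we show in Section~\ref{sec:sparse} that the edges of a $C_n$-free graph that lie in short odd cycles form a graph of average degree at most about $n$. The other edges form a locally bipartite graph. In Section~\ref{sec:main} we cut the latter into pieces and choose a bipartition of each piece at random. This maps the vertices into $\{0,1\}^k$, like the decompositions of~\cite{LSS,JS}, and the Cauchy--Schwarz inequality shows that the image is large. It takes the place of the nonlinear optimisation in~\cite{JS}. Since $n$ is tiny compared with $2^k$, we cannot afford to lose a small proportion of all vertices. We therefore first set aside the cliques that look like those of an extremal colouring, and incur losses only on what remains.

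\section{Finding Short Odd Cycles}\label{sec:upper}

In this section we prove that $L(k)\leq1000k^2$. The argument combines tensor products of orthogonal representations~\cite{Lov} with a dimension count in the spirit of Haemers' bound and its version for subspaces~\cite{Hae,BC}.

\subsection{Random Shifts}
We use the random clustering of Miller, Peng and Xu~\cite{MPX}. Let $H$ be a graph and $\mu>0$. Give the vertices $z$ independent \emph{shifts} $\xi_z$, exponentially distributed with mean $\mu$. For $a>0$ put
\[
\phi_z(v)=\xi_z-d_H(z,v),\qquad\phi(v)=\max_z\phi_z(v),\qquad Z_a(v)=\{z:\phi_z(v)\geq\phi(v)-a\}.
\]
Along an edge, $\phi$ and each finite $\phi_z$ change by at most $1$. Since $\phi(v)\geq\xi_v\geq0$, every $z\in Z_a(v)$ has $d_H(z,v)\leq\xi_z+a$. If shifts are chosen for $k$ graphs on $N$ vertices, then by the union bound
\begin{equation}\label{eq:shifts}
\Prob\big(\text{all shifts are at most }\mu\log(4kN)\big)\geq3/4.
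\end{equation}
The following estimate is from~\cite{MPVX}.

\begin{lemma}\label{tail}
For every vertex $v$ and integer $j\geq1$ we have $\Prob(|Z_a(v)|>j)\leq(1-e^{-a/\mu})^j$.
\end{lemma}

\begin{proof}
We may assume that the component of $v$ has more than $j$ vertices. Condition on the set $J$ of the $j$ vertices $z$ with largest $\phi_z(v)$, and on the shifts outside $J$. Let $y=\max_{z\notin J}\phi_z(v)$. The shifts in $J$ are still independent, each conditioned on $\phi_z(v)>y$. By memorylessness each satisfies $\phi_z(v)\leq y+a$ with probability at most $1-e^{-a/\mu}$. If $|Z_a(v)|>j$ then all $j$ of these events occur.
\end{proof}

\subsection{Subspaces}
The next lemma is essentially due to Alon and Kahale~\cite{AK}.

\begin{lemma}\label{three}
Let $g$ be odd and let $H$ be a graph on at most $2^g$ vertices with no odd cycle of length at most $g$. If $(y_v)_{v\in V(H)}$ are vectors with $y_u\perp y_v$ for all distinct non-adjacent $u,v$, then $\|\sum_vy_v\|^2\leq3\sum_v\|y_v\|^2$.
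\end{lemma}

\begin{proof}
Discard the zero vectors, normalise the others, and write their Gram matrix as $I+M$. As $M$ is supported on the edges of $H$, the trace of $M^g$ is zero. The eigenvalues of $M$ are at least $-1$, so the largest one, $\lambda$, has $\lambda^g\leq2^g$. Hence $\|I+M\|\leq3$.
\end{proof}

In the following construction, unit vectors are turned into involutions by means of anticommuting matrices, as in the work of Tsirelson~\cite{Tsi}.

\begin{lemma}\label{rep}
Let $\mu>2$, and fix shifts on a graph $H$ that has no odd cycle of length at most $2(\max_z\xi_z+\mu)+1$. Put $m(v)=|Z_\mu(v)|$. Then there are Euclidean spaces $W\neq0$ and $E$, and subspaces $U_v\subseteq W\oplus E$ for $v\in V(H)$, such that
\begin{enumerate}[(i)]
\item $\dim U_v=\frac12\dim W$;
\item $U_u\perp U_v$ whenever $uv\in E(H)$;
\item the projection of any $y\in U_v$ onto $E$ has squared norm at most $\frac{4m(v)}{\mu-2}\|y\|^2$.
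\end{enumerate}
\end{lemma}

\begin{proof}
Write $Z(v)=Z_\mu(v)$ and $N=v(H)$. Define $f_v,w_v\in\mathbb R^{V(H)}$ by
\[
f_v(z)=\max\{0,\mu-2-\phi(v)+\phi_z(v)\},\qquad w_v=f_v/\|f_v\|_2,
\]
and note that $\|f_v\|_2\geq\mu-2$. If $uv$ is an edge, then $f_u$ and $f_v$ are both supported on $Z(v)$, and they differ by at most $2$ in each coordinate. From the identity
\[
w_u-w_v=\frac{f_u-f_v+(\|f_v\|_2-\|f_u\|_2)w_v}{\|f_u\|_2}
\]
we obtain, for $z\in Z(v)$,
\begin{equation}\label{eq:eps}
|w_u(z)-w_v(z)|\leq\eps_v(z):=\frac{2+2\sqrt{m(v)}\,w_v(z)}{\mu-2}.
\end{equation}
By the Cauchy--Schwarz inequality, $\sum_{z\in Z(v)}\eps_v(z)\leq4m(v)/(\mu-2)$.

Let $W=\mathbb R^{2^N}$. Take symmetric, traceless, pairwise anticommuting matrices $(\gamma_z)_{z\in V(H)}$ on $W$ with $\gamma_z^2=I$. For instance, the $i$th matrix may be
\[
\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(i-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes\begin{pmatrix}1&0\\0&1\end{pmatrix}^{\otimes(N-i)}.
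\]
Let $x_v(z)=(-1)^{d_H(z,v)}w_v(z)$ for $z\in Z(v)$, and $x_v(z)=0$ otherwise. As $x_v$ is a unit vector, $\sum_zx_v(z)\gamma_z$ is a symmetric traceless involution. Its $1$-eigenspace $W_v$ therefore has dimension $\frac12\dim W$. For $a\in W_u$ and $b\in W_v$ we have
\begin{equation}\label{eq:ab}
2\langle a,b\rangle=\sum_z\big(x_u(z)+x_v(z)\big)\langle a,\gamma_zb\rangle.
\end{equation}

We now cancel these inner products on the edges of $H$. For $z\in Z(v)$, let $\chi^-_{v,z}$ and $\chi^+_{v,z}$ in $L^2(\mathbb R)$ be the indicator functions of $[w_v(z)-\eps_v(z),w_v(z)]$ and $[w_v(z),w_v(z)+\eps_v(z)]$. Define a linear map $e_{v,z}:W_v\to(L^2(\mathbb R)\oplus L^2(\mathbb R))\otimes W$ by
\[
e_{v,z}(a)=\begin{cases}(\chi^-_{v,z},\chi^+_{v,z})\otimes a&\text{if $d_H(z,v)$ is even},\\
-(\chi^+_{v,z},-\chi^-_{v,z})\otimes\gamma_za&\text{if $d_H(z,v)$ is odd}.\end{cases}
\]
Put $e_{v,z}=0$ for $z\notin Z(v)$. We claim that for every edge $uv$, every $z$, and all $a\in W_u$ and $b\in W_v$,
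\begin{equation}\label{eq:cancel}
\langle e_{u,z}(a),e_{v,z}(b)\rangle=-\big(x_u(z)+x_v(z)\big)\langle a,\gamma_zb\rangle.
\end{equation}
If $z\notin Z(u)\cap Z(v)$ then both sides vanish. Otherwise $u$ and $v$ are within distance $\xi_z+\mu$ of $z$, so their distances from $z$ have opposite parities. By symmetry suppose that $d_H(z,u)$ is even. By \eqref{eq:eps}, $|w_u(z)-w_v(z)|$ is at most both $\eps_u(z)$ and $\eps_v(z)$. Hence
\[
\langle\chi^-_{u,z},\chi^+_{v,z}\rangle-\langle\chi^+_{u,z},\chi^-_{v,z}\rangle=w_u(z)-w_v(z)=x_u(z)+x_v(z),
\]
which proves \eqref{eq:cancel}.

Let $e_v=2^{-1/2}\bigoplus_ze_{v,z}$, let $E$ be the span of the images of these maps, and let $U_v=\{(a,e_v(a)):a\in W_v\}$. Then (i) is clear, (ii) follows from \eqref{eq:ab} and \eqref{eq:cancel}, and (iii) holds because $\|e_v(a)\|^2=\|a\|^2\sum_{z\in Z(v)}\eps_v(z)$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{girth}]
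Let $N=2^k+1$, and suppose that $G$ is a $k$-coloured $K_N$ with no monochromatic odd cycle of length at most $1000k^2$. Choose independent shifts of mean $\mu=120k+2$ on each $G_i$, and let $m_i(v)$ be the size of $Z_\mu(v)$ in $G_i$. Lemma~\ref{tail} gives $\Prob(m_i(v)>j)\leq(2/3)^j$, whence $\E(4/3)^{m_i(v)}\leq4$. By independence,
\[
\Prob\Big(\sum_im_i(v)\geq10k\Big)\leq\big(4\cdot(3/4)^{10}\big)^k<0.23^k.
\]
Since $0.23^kN<3/4$, by \eqref{eq:shifts} we can fix shifts that are all at most $\mu\log(4kN)$ and satisfy $\sum_im_i(v)<10k$ for every $v$. We have $\log(4kN)+1\leq3.5k$ and $2\mu\cdot3.5k+1\leq1000k^2$. So Lemma~\ref{rep} applies to each $G_i$ and gives subspaces $U_{v,i}\subseteq W_i\oplus E_i$.

Inside $\bigotimes_i(W_i\oplus E_i)$ consider the subspaces $W=\bigotimes_iW_i$ and $U_v=\bigotimes_iU_{v,i}$. The $U_v$ are pairwise orthogonal, and their dimensions sum to $2^{-k}N\dim W>\dim W$. Hence there is a non-zero vector $y=\sum_vy_v$, with $y_v\in U_v$, that is orthogonal to $W$.

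Let $Q_i$ be the projection onto $E_i$ in the $i$th factor. These projections commute and $\prod_i(I-Q_i)y=0$, so $\|y\|^2\leq\sum_i\|Q_iy\|^2$. If the edge $uv$ has a colour $j\neq i$, then $Q_iy_u\perp Q_iy_v$, since $Q_i$ does not act on the $j$th factor. By Lemma~\ref{three} (with $g=2k+1$) and Lemma~\ref{rep}(iii),
\[
\|y\|^2\leq3\sum_i\sum_v\|Q_iy_v\|^2\leq\sum_v\|y_v\|^2\sum_i\frac{12m_i(v)}{120k}<\sum_v\|y_v\|^2=\|y\|^2,
\]
a contradiction.
\end{proof}

We will apply this bound in the following form.

\begin{lemma}\label{kraft}
Let $g=1000k^2$ and $\rho\geq0$. Let $H_1,\ldots,H_k$ be graphs on a common vertex set, none having an odd cycle of length at most $(\rho+1)g$. Let $\mathcal X$ be a family of non-empty vertex sets, and let $I(X)\subseteq[k]$ for each $X\in\mathcal X$. Suppose that
\begin{enumerate}[(i)]
\item for $j\notin I(X)$, any two vertices of $X$ are joined in $H_j$ by a walk of even length at most $\rho$;
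\item for distinct $X,X'\in\mathcal X$, there is $j\notin I(X)\cup I(X')$ such that $H_j$ has an edge between $X$ and $X'$.
\end{enumerate}
Then $\sum_{X\in\mathcal X}2^{|I(X)|}\leq2^k$.
\end{lemma}

\begin{proof}
Consider the complete graph on the pairs $(X,y)$ with $y\in\{0,1\}^{I(X)}$. Colour the edge from $(X,y)$ to $(X',y')$ with a colour given by (ii) if $X\neq X'$, and with a coordinate in which $y$ and $y'$ differ if $X=X'$. In colour $j$, the vertices with $j\in I(X)$ lie in bipartite components. By (i), an odd cycle of length at most $g$ on the other vertices lifts to a closed walk in $H_j$ of odd length at most $(\rho+1)g$. So there is no monochromatic odd cycle of length at most $g$. As $L(k)\leq g$, there are at most $2^k$ vertices.
\end{proof}

\section{Colourings with No Short Odd Cycles}\label{sec:lower}

We now prove the lower bound in Theorem~\ref{girth}. As in the construction of Day and Johnson~\cite{DJ}, all monochromatic odd cycles will pass through one special vertex. Their recursion multiplies the number of colours by about $g/2$ in order to double the odd girth $g$. Ours gains a constant factor at a constant cost.

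Fix an integer $D\geq1$. A \emph{system of size $m$} consists of functions $h_1,\ldots,h_m:\mathbb Z\times\{0,1\}^m\to\mathbb R$ and $Y:\{0,1\}^m\to\mathbb Z$. A \emph{state} is a pair $(w,u)\in\mathbb Z\times\{0,1\}^m$. We call $w$ its \emph{input} and $Y(u)$ its \emph{output}. States $(w,u)$ and $(w',u')$ are \emph{separated} if for some $j$ we have $u_j\neq u'_j$ and $|h_j(w,u)-h_j(w',u')|\leq1$. A state is \emph{stable} if $h_j(w,u)<D$ whenever $u_j=0$, and $h_j(w,u)>-D$ whenever $u_j=1$.

\begin{definition}
Let $\Delta,S\geq0$ be integers. A system is a \emph{$(\Delta,S)$-filter} if the following hold.
\begin{enumerate}[(F1)]
\item If $(w,u)$ and $(w',u')$ are not separated, then $|Y(u)-Y(u')|\leq|w-w'|$. If moreover $|w-w'|\leq1$ then $Y(u)=Y(u')$, and if $w=w'$ then $u=u'$.
\item Every stable state satisfies $\min\{w,S\}\leq Y(u)\leq\max\{w,-S\}+\Delta$.
\end{enumerate}
\end{definition}

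Informally, a filter reproduces inputs from $[-S,S]$ with error at most $\Delta$, yet does not react to a unit change in the input.

\begin{lemma}\label{exact}
If there is a $(0,S)$-filter of size $m$ with $S\geq1$, then $L(m)\geq2D+3$.
\end{lemma}

\begin{proof}
For $u\in\{0,1\}^m$ let $w(u)=1$ if $Y(u)\leq0$, and $w(u)=0$ otherwise. Identify $u$ with the state $(w(u),u)$. Since $Y(u)\neq w(u)$, no such state is stable. If $u$ and $u'$ are not separated, then (F1) gives $Y(u)=Y(u')$, hence $w(u)=w(u')$, and hence $u=u'$.

Colour each pair $uu'$ with an index $j$ that separates it. Add a vertex $o$, and colour $ou$ with an index $j$ at which $u$ fails to be stable. Away from $o$, colour $j$ only joins vertices that differ in the $j$th coordinate. So an odd cycle of colour $j$ consists of $o$ and a path of odd length whose ends differ in that coordinate. One end has $h_j\geq D$ and the other has $h_j\leq-D$, while $h_j$ changes by at most $1$ along each edge of the path. The path therefore has length at least $2D+1$.
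\end{proof}

\begin{lemma}\label{base}
For every $S\geq1$ there is a $(2D,S)$-filter of size $2S$.
\end{lemma}

\begin{proof}
Put
\[
h_j(w,u)=w+\sum_{i>j}(u_i-\tfrac12)-\sum_{i<j}(u_i-\tfrac12),\qquad Y(u)=D+\sum_i(u_i-\tfrac12).
\]
Take two states with $z=u'-u\neq0$, and write $x=w'-w$ and $q=Y(u')-Y(u)$. For (F1) it suffices to show that they are separated if $|x|\leq|q|$. We may assume that $q\geq0$. As $j$ runs through the support of $z$ in increasing order, the difference $h_j(w',u')-h_j(w,u)$ starts at a value at least $x+q-1\geq-1$, ends at a value at most $x-q+1\leq1$, and moves in steps of size at most $2$. So it takes a value in $[-1,1]$, as required.

For (F2), consider a stable state and the integers $r_j=h_j-(u_j-\frac12)$. They satisfy $r_j-r_{j-1}=1-2u_j$ and $r_{2S}=w-Y+D$. If $j$ is the last index with $u_j=0$, then $r_{2S}\leq r_j\leq D$, so $Y\geq w$. If there is no such index, then $Y=D+S$. In the same way, either $Y\leq w+2D$ or $Y=D-S$.
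\end{proof}

The next lemma is the key step. One copy of the filter has its output fed back negatively into its input. This reduces its error, but spoils (F1) on one side. Two further copies restore (F1).

\begin{lemma}\label{step}
If there is a $(\Delta,S)$-filter of size $m$ with $\Delta\leq S$, then there is a $(\lfloor8\Delta/9\rfloor,\lfloor2S/3\rfloor)$-filter of size $3m$.
\end{lemma}

\begin{proof}
Write $u=(u^0,u^1,u^2)$ with $u^i\in\{0,1\}^m$, and let $Y_i=Y(u^i)$. For an input $w$ put
\[
w_0=\Big\lfloor\frac{3w-Y_0}2\Big\rfloor,\qquad z=2w+Y_0,\qquad w_1=\Big\lfloor\frac z2\Big\rfloor,\qquad w_2=\Big\lceil\frac z2\Big\rceil.
\]
To the $j$th coordinate of $u^i$ we assign the function $h_j(w_i,u^i)$, and the new output is $Y^*=\lfloor(Y_1+Y_2)/3\rfloor$. If two states are not separated, then neither are their components $(w_i,u^i)$, for any $i$. If a state is stable, then so are its three components.

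For (F1), take two states that are not separated. Let $x\geq0$, $x_0$ and $q$ be the differences in $w$, $w_0$ and $Y_0$ respectively. Then
\[
|x_0-(3x-q)/2|\leq1/2,\qquad|q|\leq|x_0|,\qquad\text{and $q=0$ if $|x_0|\leq1$.}
\]
We claim that
\begin{equation}\label{eq:q}
-4x\leq q\leq x,\qquad\text{and $q\leq0$ if $x=1$.}
\end{equation}
If $q>x$, then $-(q+1)/2\leq x_0\leq q-1$. Thus $|x_0|<q$ or $|x_0|\leq1$, and both are impossible. If $x=q=1$ then $x_0=1$, which is again impossible. If $q<0$, then $|q|\leq|x_0|\leq(3x+|q|+1)/2$, so $|q|\leq3x+1$. This is at most $4x$ unless $x=0$, and in that case $|x_0|\leq1$ forces $q=0$. This proves \eqref{eq:q}.

It follows that $z$ changes by at most $3x$. As $w_1$ and $w_2$ are non-decreasing functions of $z$ with sum $z$, the absolute values of their changes sum to at most $3x$. So $Y_1+Y_2$ changes by at most $3x$, and $Y^*$ by at most $x$. If $x=1$, then $z$ changes by at most $2$. Each of $w_1,w_2$ then changes by at most $1$, so $Y_1$, $Y_2$ and $Y^*$ do not change. If $x=0$, then $q=0$, so no $w_i$ changes and hence no $u^i$ changes. This proves (F1).

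For (F2), take a stable state and let $S^*=\lfloor2S/3\rfloor$. Either $Y_0\geq S$ or $Y_0\geq w_0$. The latter gives $3Y_0\geq3w-1$, that is, $Y_0\geq w$. Likewise, either $Y_0\leq-S+\Delta\leq-S^*+2\Delta/3$, or $Y_0\leq w_0+\Delta$, which gives $Y_0\leq w+2\Delta/3$. Consequently
\[
3\min\{w,S^*\}\leq z\leq3\max\{w,-S^*\}+2\Delta/3.
\]
Since $w_1$ and $w_2$ are integers that differ by at most $1$, adding (F2) for these two components gives
\[
\min\{z,2S\}\leq Y_1+Y_2\leq\max\{z,-2S\}+2\Delta.
\]
Hence $3\min\{w,S^*\}\leq Y_1+Y_2\leq3\max\{w,-S^*\}+8\Delta/3$. Dividing by $3$ and rounding down completes the proof.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{girth}]
Let $t$ be least with $(9/8)^t>2D$. Put $\Delta_0=2D$, $S_0=\lceil3(3/2)^t\rceil$, $\Delta_{i+1}=\lfloor8\Delta_i/9\rfloor$ and $S_{i+1}=\lfloor2S_i/3\rfloor$. By induction, for $i\leq t$,
\[
\Delta_i<(9/8)^{t-i}\leq3(3/2)^{t-i}-2\leq S_i.
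\]
In particular $\Delta_t=0$ and $S_t\geq1$. Lemmas~\ref{base} and~\ref{step} give a $(0,S_t)$-filter of size
\[
2S_0\cdot3^t\leq8(9/2)^t\leq8(9/8)^{13t}\leq8(9D/4)^{13}.
\]
The function $L$ is non-decreasing, as one sees by joining two copies of a colouring in a new colour and deleting a vertex. So Lemma~\ref{exact} gives $L(k)\geq2D+3$ for $D=\lfloor\frac49(k/8)^{1/13}\rfloor$, and this is trivially true if $D=0$. Finally, $2D+3>\frac34k^{1/13}+1$.
\end{proof}

\section{Edges in Short Odd Cycles}\label{sec:sparse}

The aim of this section is the following bound of Erd\H{o}s--Gallai type. It is important later that the constant is close to $1$.

\begin{proposition}\label{sparse}
There is an absolute constant $A_1$ with the following property. Let $\Lambda,T$ be positive integers and let $n\geq A_1\Lambda(T+\Lambda^4)$ be odd. Let $H$ be a $C_n$-free graph on at most $e^\Lambda$ vertices. If every edge of a subgraph of $H$ lies in an odd cycle of $H$ of length at most $T$, then that subgraph has average degree at most $1.001n$.
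\end{proposition}

Call a graph $F$ \emph{$(m,\ell)$-linked} if it has minimum degree at least $m$ and $F-Z$ has diameter at most $\ell$ for every set $Z$ of at most $m$ vertices. We find linked subgraphs by maximising a weighted density, as in work of Tomon~\cite{Tom}.

\begin{lemma}\label{linked}
Let $\Lambda\geq1$ and $\kappa=10^{-4}/\Lambda$. Every graph with at most $e^\Lambda$ vertices and average degree $d>0$ has a $(\kappa d/40,10^6\Lambda^2)$-linked subgraph with average degree at least $0.9999d$ and minimum degree at least $0.9999d/2$.
\end{lemma}

\begin{proof}
Choose a non-empty subgraph $F$ maximising $\gamma=e(F)/v(F)^{1+\kappa}$, and let $\nu=v(F)$. Then $\gamma\geq e^{-\kappa\Lambda}d/2\geq0.9999d/2$. The average degree of $F$ is at least $2\gamma$, and by maximality every degree is at least $\gamma(\nu^{1+\kappa}-(\nu-1)^{1+\kappa})\geq\gamma$.

Let $X$ be a set of $a\leq\nu/2$ vertices with $b$ neighbours outside $X$. We claim that $b\geq\kappa a/4$, and may assume that $b\leq a/2$. Every edge either avoids $X$ or lies within $X$ and its neighbours. So maximality gives
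\[
\nu^{1+\kappa}\leq(a+b)^{1+\kappa}+(\nu-a)^{1+\kappa}\leq\nu^\kappa\big((3/4)^\kappa(a+b)+\nu-a\big).
\]
Thus $b\geq((4/3)^\kappa-1)a\geq\kappa a/4$.

Now let $|Z|\leq\kappa d/40\leq\kappa\gamma/16$. In $F-Z$, every ball of radius $1$ has at least $\gamma/2$ vertices. From then on each increase of the radius multiplies its size by at least $1+\kappa/8$, until it has more than $\nu/2$ vertices. This takes at most $9\Lambda/\kappa+1$ steps, and any two balls with more than $\nu/2$ vertices meet.
\end{proof}

The next lemma uses short even cycles to adjust the length of a path, an idea of Liu and Montgomery~\cite{LM}.

\begin{lemma}\label{adjust}
Let $\ell\geq2$ be an integer, let $F$ be a bipartite $(m,\ell)$-linked graph, and let $x,y$ be distinct vertices. Suppose that $10\ell^2\leq p\leq m/2$ and $p\equiv d_F(x,y)\pmod2$. Then $F$ has an $xy$-path of length $p$.
\end{lemma}

\begin{proof}
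We regard $x$ and $y$ as used from the start. Fewer than $m$ vertices will be used in all, so we can always avoid those used earlier. First find $\ell$ disjoint cycles of length at most $\ell+2$, each by joining two neighbours of some vertex by a short path that avoids that vertex. On each cycle mark two vertices so that the two arcs between them differ in length by $2$.

Using connecting paths of length at most $\ell$, build a path that starts at $x$, runs along the shorter arc of each cycle in turn, and otherwise avoids the cycles. Its length is at most $2\ell^2$. Extend it greedily to length $p-\ell$, and then join its end to $y$ by a path of length at most $\ell$. The resulting $xy$-path has length between $p-\ell$ and $p$, and of the same parity as $p$. Switching a suitable number of arcs gives length exactly $p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sparse}]
Put $\ell=10^6\Lambda^2$, $m=\lfloor10^{-10}n/\Lambda\rfloor$ and $q=20\ell^2$. By the choice of $A_1$, we may assume that $m$ exceeds $T+\Lambda^4$ by any constant factor we wish. By Lemma~\ref{linked}, applied to a maximum cut, every subgraph of $H$ with average degree at least $10^{-4}n$ contains a bipartite $(m,\ell)$-linked graph.

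Suppose that the proposition fails. Lemma~\ref{linked} gives an $(m,\ell)$-linked graph $F\subseteq H$ with at least $1.0008n$ vertices and minimum degree at least $0.5004n$, each of whose edges lies in an odd cycle of length at most $T$. Let $F_0\subseteq F$ be bipartite and $(m,\ell)$-linked. Take an edge $ab$ of $F_0$ and an odd cycle $C$ through it with $|C|\leq T$, and let $Z=V(C)\setminus\{a,b\}$. By Lemma~\ref{adjust}, $F_0-Z$ has an $ab$-path of odd length between $m/4$ and $m/3$. We prove the following.

\smallskip
\emph{Claim. If $P$ is an $ab$-path in $F-Z$ with $m/4\leq|P|<n$, and $q'\in[q,2q]$ is even, then $F-Z$ has an $ab$-path of length $|P|+q'$.}
\smallskip

Every even number that is at least $q$ is a sum of even numbers from $[q,2q]$. So the claim yields an $ab$-path of length $n-|C|+1$ in $F-Z$. Together with $C-ab$ it forms a copy of $C_n$, a contradiction.

To prove the claim, call a vertex of $F-Z-V(P)$ \emph{rich} if it has at least $0.5002n$ neighbours on $P$. A rich vertex is adjacent to both ends of at least $0.0004n-1\geq2q$ edges of $P$. If there are at least $2q$ rich vertices, we insert $q'$ of them into distinct edges of $P$ and are done.

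Otherwise, deleting $Z$, $V(P)$ and the rich vertices from $F$ leaves a non-empty graph of minimum degree at least $10^{-4}n$. Let $F_1$ be a bipartite $(m,\ell)$-linked subgraph of it. As $F$ is linked, we can greedily find $\lfloor m/(4\ell)\rfloor$ disjoint paths from $F_1$ to $P$ in $F-Z$, each of length at most $\ell$ and meeting $F_1\cup P$ only in its ends. For each of them, add together its length, the position of its end on $P$, and the side ($0$ or $1$) of its end in $F_1$. At least half of the paths give sums of the same parity. Two of these, $Q_1$ and $Q_2$, have ends at distance $\delta=O(n\ell/m)=O(\Lambda^3)$ along $P$. The number $p=q'+\delta-|Q_1|-|Q_2|$ lies between $10\ell^2$ and $m/2$, and has the right parity for Lemma~\ref{adjust} to join the other ends of $Q_1$ and $Q_2$ by a path of length $p$ in $F_1$. Replacing the segment of $P$ of length $\delta$ by this detour proves the claim.
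\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

Let $k\geq2$, let $n\geq Ak^9$ be odd, and let $N=2^{k-1}(n-1)+1$. In view of \eqref{eq:EG}, we suppose that $G$ is a $k$-coloured $K_N$ with no monochromatic $C_n$, and seek a contradiction. Set
\begin{gather*}
\Lambda=\lceil\log N\rceil,\qquad\eps=10^{-4}/k,\qquad g=1000k^2,\qquad\mu=12gk/\eps,\\
r=\lceil\mu\log(4kN)\rceil,\qquad s=16r\Lambda,\qquad M=4\cdot10^8k^2,\qquad T=3rg+Ms.
\end{gather*}
Then $\Lambda\leq k+\log n+1$, $r=O(k^4\Lambda)$ and $T=O(k^6\Lambda^2)$. We take $A$ large enough that $n\geq A_1\Lambda(T+\Lambda^4)$, that $T\leq n/100$, and that $k^2/n$ is sufficiently small. In particular, Proposition~\ref{sparse} applies to every colour class.

For an edge $e$, let $\lambda(e)$ be the length of a shortest monochromatic odd cycle through $e$, with $\lambda(e)=\infty$ if there is none.

\begin{lemma}\label{lip}
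If $e$ and $f$ lie on a monochromatic cycle of length $p$, then $\lambda(f)\leq\lambda(e)+p$.
\end{lemma}

\begin{proof}
Let $C$ be a monochromatic odd cycle through $e$, and suppose that $f$ is not on $C$. The given cycle contains a path through $f$ that has distinct ends on $C$ and is otherwise disjoint from $C$. With one of the two arcs of $C$, this path forms an odd cycle.
\end{proof}

\begin{lemma}\label{flex}
Let $K$ be a set of at least $0.55n$ vertices that spans no edge of $G_j$, and suppose that any two vertices of $K$ have at least $0.55n$ common neighbours in $G_j$. If a vertex $v$ has at least two $G_j$-neighbours in $K$, then every edge $e$ of $G_j$ from $v$ to $K$ has $\lambda(e)>T$.
\end{lemma}

\begin{proof}
Let $u,u'\in K$ be distinct $G_j$-neighbours of $v$, and suppose that $vu$ lies on an odd cycle $C\subseteq G_j$ with $|C|\leq T$. Then $G_j$ has a $uu'$-path $P$ of odd length at most $T$: take an arc of $C$ if $u'$ is on $C$, and otherwise replace $vu$ by $vu'$. Alternating between $K$ and common neighbours, we can greedily find a $uu'$-path of length $n-|P|$ in $G_j$ that is internally disjoint from $P$. This gives a monochromatic $C_n$.
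\end{proof}

\subsection{Cores}
Let $K$ be a monochromatic clique on at least $0.6n$ vertices, and write $c(K)$ for its colour. Let $K^+$ consist of $K$ and all vertices with at least $0.55n$ neighbours in $K$ in colour $c(K)$. We have
\begin{equation}\label{eq:plus}
|K^+|\leq n-1.
\end{equation}
Indeed $|K|\leq n-1$, and by Dirac's theorem any $n$ vertices of $K^+$ that include $K$ would span a monochromatic $C_n$.

Call $K$ a \emph{core} if, for every $j\neq c(K)$, any two vertices of $K$ have at least $0.55n$ common neighbours in $G_j$. Fix a maximal family $\cK$ of disjoint cores, and put
\[
R=V(G)\setminus\bigcup_{K\in\cK}K^+,\qquad h=2^{k-1}-|\cK|.
\]
Then $R$ contains no core, and by \eqref{eq:plus},
\begin{equation}\label{eq:R}
|R|>h(n-1).
\end{equation}
All the losses below will be small compared with $|R|$.

\subsection{Pieces}
By Proposition~\ref{sparse}, $R$ spans at most $kn|R|$ edges with $\lambda(e)\leq T$. So we can fix $t\in\{3rg+is:i\in[M]\}$ such that $R$ spans at most $kn|R|/M$ edges with $t-s<\lambda(e)\leq t$. Call an edge \emph{long} if $\lambda(e)>t$, \emph{short} if $\lambda(e)\leq t-s$, and \emph{borderline} otherwise. Let $B_j$ and $S_j$ be the graphs on $V(G)$ formed by the long and the short edges of colour $j$. Thus $B_j$ has no closed walk of odd length at most $t$, and every edge of a monochromatic triangle is short. By Lemma~\ref{lip}, no monochromatic cycle of length at most $s$ has both a long and a short edge. We will mostly use this as follows.

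\begin{lemma}\label{mix}
Let $P\subseteq E(B_j)$ and $Q\subseteq E(S_j)$ have at most $s$ edges in total. If $P$ and $Q$ have the same set of vertices of odd degree, then this set is empty.
\end{lemma}

\begin{proof}
The set $P\cup Q$ decomposes into cycles, and each of them lies within $P$ or within $Q$.
\end{proof}

Choose shifts of mean $\mu$ on each $B_j$, and call $v$ \emph{safe} if $|Z_{3g}(v)|=1$ in all $k$ of these graphs. By Lemma~\ref{tail}, a vertex fails to be safe with probability at most $3gk/\mu=\eps/4$. By Markov's inequality and \eqref{eq:shifts}, we can fix shifts that are all at most $r$ and leave at most $\eps|R|/2$ vertices of $R$ unsafe. By the choice of $t$, at most $\eps|R|/2$ vertices of $R$ send more than $10^{-4}n$ borderline edges into $R$. Delete the vertices of both kinds from $R$ to obtain a set $R'$ with $|R'|\geq(1-\eps)|R|$.

For $v\in R'$, let $z_j(v)$ be the unique vertex $z$ maximising $\phi_z(v)$ in $B_j$. Its distance from $v$ in $B_j$ is at most $r$, and we let $\sigma_j(v)\in\mathbb Z_2$ be the parity of that distance. The fibres of $z_j$ partition $R'$ into \emph{$j$-pieces}, which have two properties.
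\begin{enumerate}[(P1)]
\item Any $u,v$ in the same $j$-piece are joined in $B_j$ by a walk of length at most $2r$ and parity $\sigma_j(u)+\sigma_j(v)$.
\item If $u,v\in R'$ are joined in $B_j$ by a walk of length $p\leq3g$, then they lie in the same $j$-piece and $p\equiv\sigma_j(u)+\sigma_j(v)\pmod 2$.
\end{enumerate}
The first is clear. For the second, suppose that $z=z_j(u)$ and $z'=z_j(v)$ differ. Since $u$ and $v$ are safe,
\[
6g<\phi_z(u)-\phi_{z'}(u)+\phi_{z'}(v)-\phi_z(v)\leq2p,
\]
which is false. The statement about parity then follows from (P1), as $2r+3g\leq t$.

Say that $u,v\in R'$ \emph{agree in colour $j$} if they lie in the same $j$-piece and $\sigma_j(u)=\sigma_j(v)$. In that case $uv$ does not have colour $j$, since otherwise (P1) would give an odd cycle of length at most $2r+1$ through a long edge.

\subsection{Clusters}
A subset of $R'$ whose vertices agree in all colours but one is therefore a monochromatic clique in the remaining colour. Let $\cL$ be a maximal family of disjoint such sets of size at least $0.7n$, and put
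\[
R''=R'\setminus\bigcup_{K\in\cL}K^+.
\]
By \eqref{eq:plus},
\begin{equation}\label{eq:split}
(n-1)|\cL|+|R''|\geq(1-\eps)|R|.
\end{equation}
We call the members of $\cK\cup\cL$ \emph{clusters}. They are pairwise disjoint. If $K$ is a cluster and $j\neq c(K)$, then any two vertices of $K$ are joined in $B_j$ by a walk of even length at most $2r$. For $K\in\cL$ this is (P1). For $K\in\cK$, Lemma~\ref{flex} gives such a walk of length at most $2$.

Say that a colour $j$ is \emph{available} for distinct clusters $K,K'$ if $j\notin\{c(K),c(K')\}$ and $B_j$ has an edge between them.

\begin{lemma}\label{cluster}
The clusters have the following properties.
\begin{enumerate}[(i)]
\item Let $K$ be a cluster and $v\notin K$, and suppose that $K\in\cK$ or $v\in R'$. Then all but at most $0.01n$ of the edges from $v$ to $K$ are long or have colour $c(K)$. If also $v\notin K^+$, then $v$ sends to $K$ a long edge whose colour is not $c(K)$.
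\item Every pair of distinct clusters has an available colour.
\item For each $K\in\cL$ there is a colour $j(K)\neq c(K)$ such that, for every other cluster $K'$, some colour different from $j(K)$ is available for $K,K'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $j\neq c(K)$. If $K\in\cK$, then by Lemma~\ref{flex} at most one edge of colour $j$ from $v$ to $K$ is not long. If $K\in\cL$, then at most one is short, by (P1) and Lemma~\ref{mix}, and $v$ sends at most $10^{-4}n$ borderline edges to $K$. This proves the first statement. The second follows because a vertex outside $K^+$ sends at least $0.05n$ edges to $K$ in colours other than $c(K)$.

(ii) Let $K,K'$ be distinct clusters and $i=c(K)$. Suppose that $uv$ and $u'v'$ are disjoint edges of colour $i$, with $u,u'\in K$ and $v,v'\in K'$. If $c(K')=i$, then $K\cup K'$ spans a monochromatic $C_n$. If not, $B_i$ has a $vv'$-path $P$ of length at most $2r$, and $P$ avoids the short edge $uu'$. The walk $uvPv'u'$ contains a $uu'$-path, which must use an edge of $P$. Adding $uu'$ gives a cycle of length at most $s$ with a long and a short edge. Both cases are impossible. So the edges of colour $c(K)$ between $K$ and $K'$ form a star, and the same holds for $c(K')$. Let $X$ be a set of at most two vertices that meets all these edges.

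Now suppose that $K\in\cL$ or $K'\in\cK$, as we may by symmetry. Applying (i) to $K'$, we find that
\begin{equation}\label{eq:avail}
\parbox{0.8\textwidth}{each vertex of $K\setminus X$ is joined to all but at most $0.01n+2$ vertices of $K'$ by long edges of available colours.}
\end{equation}
In particular, some colour is available.

(iii) Suppose that the statement fails for $K$. Then for each $j\neq c(K)$ there is a cluster $K'$ such that $j$ is the only colour available for $K,K'$. By \eqref{eq:avail}, after deleting at most two vertices of $K$, any two of the others have at least $0.58n-4\geq0.55n$ common neighbours in $G_j$. Doing this for every $j$ deletes at most $2k$ vertices and leaves a core inside $R$, a contradiction.
\end{proof}

We can now bound $h$ in two ways.

\begin{lemma}\label{count1}
We have $h\geq(1+1/k)|\cL|$.
\end{lemma}

\begin{proof}
Choose $j^*$ so that $j(K)=j^*$ for at least $|\cL|/k$ members $K$ of $\cL$. Put $I(K)=\{c(K),j^*\}$ for these, and $I(K)=\{c(K)\}$ for all other clusters. By Lemma~\ref{cluster}(ii) and (iii), Lemma~\ref{kraft} applies to the family of clusters, with $H_j=B_j$ and $\rho=2r$. It gives $2|\cK|+2|\cL|+2|\cL|/k\leq2^k$.
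\end{proof}

For the second bound, give each $j$-piece, for each $j$, an independent uniformly random element of $\mathbb Z_2$. For $v\in R'$, let $\pi_j(v)$ be the sum of $\sigma_j(v)$ and the element given to the $j$-piece of $v$. This defines a random map $\pi:R'\to\mathbb Z_2^k$.

\begin{lemma}\label{count2}
We have $2h\geq2(1-\eps)|\cL|+\E|\pi(R'')|$.
\end{lemma}

\begin{proof}
Fix $\pi$, and obtain $H_j$ from $B_j$ by adding all pairs $u,v\in R'$ with $\pi_j(u)\neq\pi_j(v)$. Consider a cycle of length at most $3g$ in $H_j$. If it avoids $R'$, then it lies in $B_j$ and is even. Otherwise, cut it at its vertices in $R'$. A segment from $u$ to $v$ is a new edge or a walk in $B_j$, so by (P2) its length has parity $\pi_j(u)+\pi_j(v)$. The cycle is again even.

Apply Lemma~\ref{kraft} with $\rho=2$ to the following family. Take the cores $K\in\cK$, with $I(K)=\{c(K)\}$. From each non-empty fibre of $\pi$ take one vertex $v$, with $I(\{v\})=\emptyset$. The second hypothesis holds by Lemma~\ref{cluster}(i) and (ii) and the definition of $H_j$. We conclude that $|\pi(R')|\leq2h$.

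For $K\in\cL$ and $j\neq c(K)$, the function $\pi_j$ is constant on $K$. By (P2), the ends of an edge of $B_j$ inside $R'$ have different values of $\pi_j$. So Lemma~\ref{cluster}(i) and (ii) show that the sets $\pi(K)$ for $K\in\cL$, together with $\pi(R'')$, are pairwise disjoint. Finally, the edges inside $K\in\cL$ are short, so by (P1) and Lemma~\ref{mix} the vertices of $K$ lie in distinct $c(K)$-pieces. Hence $\E|\pi(K)|=2-2^{1-|K|}\geq2(1-\eps)$.
\end{proof}

\subsection{The Remaining Vertices}
A cluster accounts for at most $n-1$ vertices and two points of the hypercube. We show that the vertices of $R''$ use the hypercube less efficiently.

\begin{lemma}\label{rest}
We have $\E|\pi(R'')|\geq2.01|R''|/n$.
\end{lemma}

\begin{proof}
Let $b=4\cdot10^4k$. Call a piece \emph{small} if it contains at most $b$ vertices of $R''$, and \emph{big} otherwise. For $v\in R''$, let $\Omega(v)$ be the set of colours $j$ for which the $j$-piece of $v$ is small, and let $\omega(v)=|\Omega(v)|$.

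We first show that short edges mostly join small pieces. Let $\Gamma_j$ be the graph on the vertices of $R''$ in big $j$-pieces, in which two vertices are adjacent if their distance in $S_j$ is $1$ or $2$.

\smallskip
\emph{Claim. The graph $\Gamma_j$ has at most $4|R''|/b$ non-isolated vertices.}
\smallskip

Otherwise a spanning forest of $\Gamma_j$ has more than twice as many edges as there are big $j$-pieces. Contracting each piece gives a multigraph that has a subgraph of minimum degree at least $3$. It therefore has a cycle (possibly a loop or a double edge) of length at most $2\log_2N+2\leq4\Lambda$. The edges of this cycle form a non-empty forest in $\Gamma_j$, so their set $O$ of vertices of odd degree is non-empty. Replace each of these edges by a path of length at most $2$ in $S_j$, and let $Q$ be the sum of the paths modulo $2$. Link consecutive edges of the cycle by walks given by (P1), and let $P$ be the sum of the walks modulo $2$. Then $O$ is the set of vertices of odd degree in both $P$ and $Q$, and they have at most $4\Lambda(2r+2)\leq s$ edges in total. This contradicts Lemma~\ref{mix} and proves the claim.

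Delete from $R''$ the non-isolated vertices of every $\Gamma_j$. This leaves a set $U_0$ with $|U_0|\geq0.9999|R''|$. Call an ordered pair $(u,v)$ of vertices of $U_0$ \emph{exceptional} if one of the following holds:
\begin{itemize}
\item $u=v$, or $uv$ is borderline;
\item $u$ and $v$ lie in a common small piece;
\item $uv$ is short and its colour is not in $\Omega(u)\cap\Omega(v)$.
\end{itemize}
Within $U_0$, an edge of $S_j$ has at most one end in a big $j$-piece, and each vertex has at most one $S_j$-neighbour lying in a big $j$-piece. So any $U\subseteq U_0$ contains at most
\[
(1+10^{-4}n+kb+2k)|U|\leq0.0002n|U|
\]
exceptional pairs.

Call a pair \emph{relevant} if it is not exceptional and $\Prob(\pi(u)=\pi(v))>0$. For such a pair, $uv$ is not long, by (P2). So it is short, and its colour lies in $\Omega(u)\cap\Omega(v)$. Let $J(u,v)$ be the set of colours $j$ for which $u$ and $v$ lie in different $j$-pieces. Then $u$ and $v$ agree in all other colours, and
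\[
J(u,v)\supseteq\Omega(u)\cup\Omega(v),\qquad\Prob(\pi(u)=\pi(v))=2^{-|J(u,v)|}.
\]
For $U\subseteq U_0$, let $E_m(U)$ count the relevant pairs in $U$ with $|J(u,v)|\leq m$. Then
\begin{equation}\label{eq:coll}
\Sigma(U):=\sum_{u,v\in U}\Prob(\pi(u)=\pi(v))\leq0.0002n|U|+\sum_{m\geq1}2^{-m-1}E_m(U).
\end{equation}
The Cauchy--Schwarz inequality, applied first to the fibres of $\pi$ and then to the expectation, gives
\begin{equation}\label{eq:CS}
|U|^2\leq\Sigma(U)\cdot\E|\pi(U)|.
\end{equation}
Applying Proposition~\ref{sparse}, for each $j$, to the subgraph of $S_j$ induced by $\{v\in U:j\in\Omega(v),\ \omega(v)\leq m\}$, we obtain
\begin{equation}\label{eq:Em}
E_m(U)\leq1.001n\sum_{v\in U:\ \omega(v)\leq m}\omega(v).
\end{equation}

Partition $U_0$ into $U_1$, $U_2$ and $U_3$ according as $\omega(v)\leq1$, $\omega(v)=2$ or $\omega(v)\geq3$. Note that $\omega2^{-\omega}\leq3/8$ for $\omega\geq3$. We distinguish two cases.

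\smallskip
\emph{Case 1: $|U_1|\geq0.05|U_0|$.} Take $U=U_0$. A relevant pair with $|J(u,v)|=1$ has $\Omega(u)=\Omega(v)=J(u,v)$. By the maximality of $\cL$, fewer than $0.7n$ vertices of $R''$ agree with a given $v\in U_1$ in all colours outside $\Omega(v)$. So $E_1(U)\leq0.7n|U_1|$. Using \eqref{eq:Em} for $m\geq2$ in \eqref{eq:coll}, we get
\[
\Sigma(U)\leq0.0002n|U|+0.175n|U_1|+1.001n\big(\tfrac14|U_1|+\tfrac12|U_2|+\tfrac38|U_3|\big)\leq0.497n|U|.
\]
By \eqref{eq:CS}, $\E|\pi(R'')|\geq0.9999|R''|/(0.497n)\geq2.01|R''|/n$.

\smallskip
\emph{Case 2: $|U_1|<0.05|U_0|$.} Take $U=U_2\cup U_3$, so that $E_1(U)=0$. A relevant pair in $U$ with $|J(u,v)|=2$ has $\Omega(u)=\Omega(v)=J(u,v)$. Fix $v\in U_2$, and let $X$ be the set of $u\in U_2$ that have $\Omega(u)=\Omega(v)$ and agree with $v$ in all colours outside $\Omega(v)$. Only the two colours of $\Omega(v)$ appear on $X$. If $|X|\geq1.6n$, then Theorem~\ref{NS} gives two monochromatic cliques in $X$, each of size at least $0.55n$, that are completely joined in the other colour $j\in\Omega(v)$. By Lemma~\ref{flex} the edges between them are long, so by (P2) both cliques lie in a single $j$-piece. This is impossible, as that piece is small. Hence $E_2(U)\leq1.6n|U_2|$. Using \eqref{eq:Em} for $m\geq3$, we get
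\[
\Sigma(U)\leq0.0002n|U|+0.2n|U_2|+1.001n\big(\tfrac14|U_2|+\tfrac38|U_3|\big)\leq0.451n|U|.
\]
By \eqref{eq:CS}, $\E|\pi(R'')|\geq0.95\cdot0.9999|R''|/(0.451n)\geq2.01|R''|/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Lemma~\ref{count1} shows that $h\geq0$, so $R$ is non-empty by \eqref{eq:R}. Put $x=(n-1)|\cL|/|R|$ and $y=|R''|/|R|$. By \eqref{eq:split}, \eqref{eq:R} and Lemmas~\ref{count1}, \ref{count2} and~\ref{rest},
\[
x+y\geq1-\eps,\qquad(1+1/k)x<1,\qquad(1-\eps)x+1.004y<1.
\]
The first two inequalities give $y>\frac1{k+1}-\eps>\frac1{2k}$. The third then gives
\[
1>(1-\eps)(x+y)+0.004y>1-2\eps+\frac{0.002}k>1.
\]
This contradiction completes the proof.
\end{proof}

\medskip
\noindent\textbf{Concluding Remarks.}
Let $n_0(k)$ be the least integer such that equality holds in \eqref{eq:EG} for all odd $n\geq n_0(k)$. We have shown that $n_0(k)$ and $L(k)$ are both $k^{\Theta(1)}$, but we have not determined the exponent of either, and we do not expect $1/13$ or $9$ to be sharp. It would be interesting to know whether $n_0(k)=O(L(k))$, so that blow-ups are essentially the only reason for Conjecture~\ref{conj} to fail. Jenssen and Skokan~\cite{JS} also describe the nearly extremal colourings when $n$ is very large. We have not addressed whether a similar description holds for $n$ polynomial in $k$.

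\end{document}
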